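\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{Optimal Buser inequalities and concentration bounds related to covariance identities in dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the best upper bound on the spectral gap of a weighted manifold in terms of its Cheeger constant, for every curvature bound $K\in\mathbb R$ and every dimension bound $N\in(1,\infty]$. The result holds for all $L^p$ spectral gaps, and the extremal space is always a symmetric model interval. In nonnegative curvature, Buser's inequality becomes $\lambda_1\le\pi^2h^2/4$. We then prove optimal bounds in this case for the higher eigenvalues and for the multi-way isoperimetric constants. Finally, we show that the best constant in E.~Milman's bound of the Poincar\'e constant by the variance of Lipschitz functions is $4$. The main tool is the one-dimensional covariance identity underlying Stein kernels, applied to the signed distance from an isoperimetric hypersurface.
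\end{abstract}

\section{Introduction}

The first nonzero eigenvalue $\lambda_1$ of the Laplacian has been compared with the isoperimetric constant $h$ ever since Cheeger \cite{Ch} proved that $\lambda_1\ge h^2/4$. The constant $1/4$ is optimal. The converse inequality, due to Buser \cite{Bu}, needs a lower bound on the Ricci curvature. Its optimal form has remained open, even for convex domains.

Buser showed that $\lambda_1\le2\sqrt{-(n-1)K}\,h+10h^2$ on closed $n$-manifolds with $\Ric\ge K$, $K\le0$. Agol and Benson (see \cite{Be}) improved this by a Sturm--Liouville comparison, carried out separately on each side of an isoperimetric hypersurface. Ledoux \cite{Le1,Le2} gave a semigroup proof with dimension-free constants. De Ponti and Mondino \cite{DM} sharpened that proof and extended it to $\mathsf{RCD}(K,\infty)$ spaces. Their bound is attained by the Gaussian measure when $K>0$. For $K=0$ it gives $\lambda_1\le\pi h^2$, the best dimension-free constant that we know of in the literature.

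In the present paper we solve the problem for smooth weighted manifolds satisfying the curvature-dimension condition $CD(K,N)$, for all $K$ and all $N>1$. Let $J_0$ be the even model density, for instance $J_0=\cosh^{n-1}$ when $\Ric\ge-(n-1)$ in dimension $n$. Define $\ell$ by $h\int_0^\ell J_0=1$. We prove that
\begin{equation}\label{intro1}
\lambda_1\le\lambda_1\big([-\ell,\ell],\,J_0(t)\,dt\big).
\end{equation}
The interval on the right satisfies $CD(K,N)$ and has Cheeger constant $h$, so the bound cannot be improved for any value of the parameters. The same statement holds for the $p$-Laplacian. In nonnegative curvature we also obtain, for every $k\ge1$,
\begin{equation}\label{intro2}
\lambda_k\le\frac{\pi^2}{4}k^2h^2,\qquad h_k\le k\,h,
\end{equation}
where $h_k$ is the $k$-th multi-way isoperimetric constant. Both bounds are optimal. The second answers a question of Funano \cite{Fu} on the growth of $h_k/h$, for which Liu \cite{Liu} had obtained the order $k\sqrt{\log(1+k)}$.

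Concentration of measure also controls the spectral gap in nonnegative curvature. Let $\sigma^2$ be the largest variance of a $1$-Lipschitz function. E.~Milman \cite{Mi1} proved that $\lambda_1^{-1}\le C\sigma^2$ with a universal constant $C$. We show that
\begin{equation}\label{intro3}
\lambda_1^{-1}\le4\sigma^2
\end{equation}
and that $4$ is the best constant.

Our starting point is the work of Saumard \cite{Sa} on Stein kernels. There, a covariance on the line is written as the integral of a derivative against a tail integral, and the Cauchy--Schwarz inequality then gives a sharp weighted Poincar\'e inequality. We use the same identity, but prescribe the tail integral as a function of the quantile. This produces a test function that lives on both sides of an isoperimetric hypersurface at once. The mean curvature of the hypersurface, which causes a loss in one-sided comparisons, enters the two sides with opposite signs and can then be eliminated. We rely on the regularity of isoperimetric regions, and do not treat nonsmooth spaces.

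Section \ref{s2} collects the covariance identities and the geometric facts that we need. Section \ref{s3} contains the proofs of \eqref{intro1} and \eqref{intro2}, and Section \ref{s4} that of \eqref{intro3}.

\section{On covariance identities and isoperimetric regions}\label{s2}

Throughout, $M$ is a smooth compact connected Riemannian manifold of dimension $n\ge1$. It is either closed, or the closure of a smoothly bounded, geodesically convex domain in a complete manifold. It carries a probability measure $d\mu=e^{-V}d\mathrm{vol}$ with $V$ smooth. For $K\in\mathbb R$ and $N\in(1,\infty]$, $N\ge n$, the condition $CD(K,N)$ means that
\[
\Ric+\nabla^2V-\frac{dV\otimes dV}{N-n}\ge K .
\]
The last term on the left is omitted if $N=\infty$, and also if $N=n$, in which case $V$ is required to be constant.

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\Delta+\nabla V\cdot\nabla$, with Neumann conditions if there is a boundary. For $1<p<\infty$ we put $q=p/(p-1)$, and denote by $\lambda^{(p)}$ the largest constant such that
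\[
\lambda^{(p)}\inf_{c\in\mathbb R}\int|F-c|^p\,d\mu\le\int|\nabla F|^p\,d\mu
\]
for all Lipschitz $F$. Thus $\lambda^{(2)}=\lambda_1$. If $A^r$ is the $r$-neighborhood of a Borel set $A$, we write
\[
\mu^+(A)=\liminf_{r\downarrow0}\frac{\mu(A^r)-\mu(A)}r,\qquad I(v)=\inf_{\mu(A)=v}\mu^+(A).
\]
The profile $I$ is positive on $(0,1)$ and symmetric about $1/2$. The Cheeger constant is $h=\inf_{0<v\le1/2}I(v)/v$, and it is positive.

Let $\nu$ be a compactly supported probability measure on $\mathbb R$ with distribution function $G$. For a bounded Borel function $g$, set $\mathcal Lg(t)=\int_{(t,\infty)}(g-\int g\,d\nu)\,d\nu$. By Fubini's theorem, every Lipschitz $f$ satisfies
\begin{equation}\label{cov}
\cov_\nu(f,g)=\int_{\mathbb R}f'(t)\,\mathcal Lg(t)\,dt .
\end{equation}
If $g$ is Lipschitz too, then $\mathcal Lg(t)=\int\big(G(s\wedge t)-G(s)G(t)\big)g'(s)\,ds$, and \eqref{cov} is Hoeffding's identity; see \cite[Section 2]{Sa}. When $\nu$ has a density $\rho$, the function $\mathcal L(\mathrm{Id})/\rho$ is its Stein kernel.

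The following consequence of \eqref{cov} is a form of the classical duality for one-dimensional Hardy inequalities. What matters for us is that its last factor does not depend on the measure.

\begin{lemma}\label{flux}
Let $d:M\to\mathbb R$ be $1$-Lipschitz, and assume that its law has a density $\rho$, with distribution function $G$. Let $y$ be Lipschitz on $[0,1]$ with $y(0)=y(1)=0$. Then, for every bounded Borel function $\xi$,
\[
(\lambda^{(p)})^{1/p}\int\xi(t)\,y(G(t))\,dt\le\Big(\int|\xi|^p\rho\,dt\Big)^{1/p}\Big(\int_0^1|y'|^q\,du\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $d$ and put $g=-y'\circ G$. Since $G$ is uniformly distributed under $\nu$, the function $g$ is centered, $\mathcal Lg=y\circ G$, and $\int|g|^qd\nu=\int_0^1|y'|^q$. Let $f$ be a primitive of $\xi$. By \eqref{cov} and H\"older's inequality, for every constant $c$,
\[
\int\xi\,(y\circ G)\,dt=\int(f-c)\,g\,d\nu\le\|f\circ d-c\|_{L^p(\mu)}\|g\|_{L^q(\nu)} .
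\]
Minimize over $c$ and use $|\nabla(f\circ d)|\le|\xi\circ d|$ almost everywhere.
\end{proof}

We now introduce the model densities. For $H\in\mathbb R$, let $J_H$ be the maximal positive solution of
\begin{equation}\label{ode}
(\log J)''+\frac{((\log J)')^2}{N-1}=-K,\qquad J(0)=1,\quad J'(0)=H .
\end{equation}
It is defined on an open interval $U_H$, and we extend it by zero. On $U_H$,
\begin{equation}\label{explicit}
J_H=\Big(\mathrm{cs}+\frac H{N-1}\,\mathrm{sn}\Big)^{N-1}\ \ (N<\infty),\qquad J_H(t)=e^{Ht-Kt^2/2}\ \ (N=\infty),
\end{equation}
where $\mathrm{cs}$ and $\mathrm{sn}$ solve $j''+\frac K{N-1}j=0$ with $(j,j')(0)=(1,0)$ and $(0,1)$ respectively. We write $U_0=(-\ell_*,\ell_*)$ and $S_H(t)=\int_0^tJ_H$.

The geometric input is the standard construction behind the L\'evy--Gromov inequality.

\begin{proposition}\label{geo}
Assume $CD(K,N)$ and let $v\in(0,1)$. There exist $H\in\mathbb R$ and a $1$-Lipschitz function $d$ on $M$ with $\mu(d<0)=v$, whose law has a density
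\[
\rho=I(v)\,\theta\,J_H .
\]
Here $0\le\theta\le1$, and $\theta$ is nondecreasing on $(-\infty,0)$ and nonincreasing on $(0,\infty)$.
\end{proposition}

\begin{proof}
We use three known facts, due in particular to Almgren, Gr\"uter, Gromov \cite{Gr}, Heintze and Karcher \cite{HK}, Bayle \cite{Ba} and Morgan \cite{Mo1,Mo2}. They are assembled for weighted manifolds with convex boundary in \cite{Mi3}, and are elementary when $n=1$.
\begin{enumerate}
\item There is an open set $A$ of measure $v$ that minimizes the perimeter. Its boundary in the interior of $M$ is $\mu$-null. The regular part $\Sigma$ of this boundary is a smooth hypersurface with weighted area $I(v)$ and constant weighted mean curvature $H$.
\item Almost every point of $M$ is joined to this boundary by a unique shortest geodesic, and this geodesic meets it orthogonally at a point of $\Sigma$.
\item Along the normal geodesic through $x\in\Sigma$, the weighted Jacobian $\mathcal J_x$ of the normal exponential map has the initial data of \eqref{ode}, and satisfies the differential equation there with $\le$ in place of $=$.
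\end{enumerate}
Let $d$ be the signed distance to the boundary of $A$, negative in $A$. Let $(t_-(x),t_+(x))$ be the interval on which the normal geodesic through $x$ stays in the interior of $M$ and realizes this distance. By the first two facts and a change of variables, the law of $d$ has density
\[
\rho(t)=\int_\Sigma\mathcal J_x(t)\,\mathbf 1_{\{t_-(x)<t<t_+(x)\}}\,e^{-V(x)}\,d\mathrm{vol}_{n-1}(x).
\]
By the third fact and Riccati comparison, $(t_-(x),t_+(x))\subset U_H$, and the ratio $\mathcal J_x/J_H$ is nonincreasing as $t$ moves away from $0$ on either side. This ratio equals $1$ at $t=0$. Integrating over $\Sigma$ gives the claim.
\end{proof}

\section{Some optimal Buser inequalities}\label{s3}

\subsection{Arbitrary curvature and dimension}

For $0<\ell<\ell_*$, define
\begin{equation}\label{Lambda}
\Lambda_p(\ell)=\inf\left\{\frac{\int_0^\ell|f'|^pJ_0\,dt}{\int_0^\ell|f|^pJ_0\,dt}\ :\ f\in W^{1,p}(0,\ell),\ f(0)=0,\ f\not\equiv0\right\}.
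\end{equation}
The infimum is attained, and $\Lambda_p$ is continuous. Extending a minimizer by a constant shows that $\Lambda_p$ is strictly decreasing. We define $\Lambda_p(\ell_*)$ as the limit of $\Lambda_p$ at $\ell_*$.

\begin{theorem}\label{main}
Assume $CD(K,N)$, with $K\in\mathbb R$ and $N\in(1,\infty]$. There is a unique $\ell_h\in(0,\ell_*]$ such that $h\int_0^{\ell_h}J_0=1$, and for every $p\in(1,\infty)$,
\begin{equation}\label{buser}
\lambda^{(p)}\le\Lambda_p(\ell_h).
\end{equation}
For each $\ell<\ell_*$, the interval $[-\ell,\ell]$ with density proportional to $J_0$ has $\ell_h=\ell$ and gives equality in \eqref{buser}.
\end{theorem}

When $K=0$ we have $J_0=1$ and $\ell_h=1/h$, so the theorem reads
\[
\lambda_1\le\frac{\pi^2}4h^2,\qquad \lambda^{(p)}\le\Big(\frac{\pi_p\,h}2\Big)^p,\qquad\text{where }\pi_p=\frac{2\pi(p-1)^{1/p}}{p\sin(\pi/p)} .
\]
Thin flat tori give equality in the first bound, which is therefore optimal for closed unweighted manifolds of every dimension. Parini \cite{Pa} and Brasco \cite{Br} found the same constants for the Dirichlet problem on convex sets, where the distance to the boundary supplies the test function and there is only one side to consider.

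Consider next Buser's original setting, $N=n\ge2$ and $K=-(n-1)$, so that $J_0=\cosh^{n-1}$. Let $(\mathbb T^{n-1},g_0)$ be a flat torus, and equip $[-\ell,\ell]\times\mathbb T^{n-1}$ with the metric $dt^2+\varepsilon^2\cosh^2(t)\,g_0$. This manifold is convex, has $\Ric\ge-(n-1)$, and satisfies $\ell_h\ge\ell$. For small $\varepsilon$, separation of variables gives $\lambda_1=\Lambda_2(\ell)$. Hence equality in \eqref{buser} also occurs without a weight.

The behavior for small $h$ is explicit whenever $K<0$. Put $R=\int_0^\infty dt/J_0$. The Cauchy--Schwarz inequality gives $\Lambda_2(\ell_h)\ge h/R$, and the test function $f(t)=\int_0^tds/J_0$ shows that $\Lambda_2(\ell_h)\sim h/R$ as $h\to0$. Under $\Ric\ge-(n-1)$, the optimal slope at $h=0$ is thus
\[
\frac{2\,\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)} ,
\]
in place of Buser's $2(n-1)$. For surfaces it equals $2/\pi$.

Finally, if $D$ is the diameter of $M$, then $\lambda_1\ge\Lambda_2(D/2)$ by the theorems of Kr\"oger \cite{Kr} and Bakry and Qian \cite{BQ}. Together with \eqref{buser} this gives $\ell_h\le D/2$, which is the bound of Gallot \cite{Ga} on the Cheeger constant (see also \cite{BBG}).

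\begin{proof}[Proof of Theorem \ref{main}]
Fix $0<m<1/h$. Choose $v\le1/2$ such that $m<v/P$, where $P=I(v)$. Let $d$, $\rho$ and $H$ be given by Proposition \ref{geo}, let $G$ be the distribution function of $d$, and write $J=J_H$, $S=S_H$. Then
\begin{equation}\label{hk}
\rho\le PJ,\qquad |G(t)-v|\le P\,|S(t)|\quad(t\in\mathbb R).
\end{equation}
In particular, the integral of $J$ over each half-line is at least $v/P>m$. By Lemma \ref{sym} below, there is $\ell<\ell_*$ with $S_0(\ell)=m$. We will show that $\lambda^{(p)}\le\Lambda$, where $\Lambda=\Lambda_p(\ell)$.

We first build a tail integral from the symmetric model. Let $f$ be a minimizer in \eqref{Lambda}. Replacing it by $\int_0^t|f'|$, we may assume that it is nondecreasing. Its Euler--Lagrange equation is
\[
J_0(t)f'(t)^{p-1}=\Lambda\int_t^\ell f^{p-1}J_0\,ds,\qquad 0\le t\le\ell .
\]
Define an even function $w$ on $\mathbb R$ by $w(S_0(t))=J_0(t)f'(t)^{p-1}$ for $0\le t\le\ell$, and $w=0$ outside $[-m,m]$. Then $w$ is nonnegative, Lipschitz and nonincreasing on $[0,\infty)$, with $w'(S_0(t))=-\Lambda f(t)^{p-1}$ for $0<t<\ell$. Put
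\[
Q_0=\int_{-\ell}^\ell w(S_0)^q\,J_0^{1-q}\,dt=2\int_0^\ell f'^{\,p}J_0\,dt=2\Lambda\int_0^\ell f^pJ_0\,dt .
\]
The change of variable $s=S_0(t)$ gives
\begin{equation}\label{model}
\int_{\mathbb R}|w'|^q\,ds=2\Lambda^q\int_0^\ell f^pJ_0\,dt=\Lambda^{q-1}Q_0 .
\end{equation}

We now transplant $w$ to $M$. The set $E=\{|S|\le m\}$ is a compact subinterval of $U_H$. Apply Lemma \ref{flux} with
\[
y(u)=w\Big(\frac{u-v}P\Big),\qquad \xi=\Big(\frac{w(S)}J\Big)^{q-1}\mathbf 1_E .
\]
The function $y$ vanishes at $0$ and $1$, because $Pm<v\le1-v$. By \eqref{hk} and the monotonicity of $w$, we have $y\circ G\ge w\circ S$. Setting $Q=\int_Ew(S)^qJ^{1-q}\,dt$, we get
\[
\int\xi\,(y\circ G)\,dt\ge Q,\qquad\int\xi^p\rho\,dt\le PQ,\qquad\int_0^1|y'|^q\,du=P^{1-q}\int_{\mathbb R}|w'|^q\,ds .
\]
The powers of $P$ cancel in Lemma \ref{flux}, and \eqref{model} yields
\begin{equation}\label{almost}
(\lambda^{(p)})^{1/p}\,Q^{1/q}\le\Lambda^{1/p}\,Q_0^{1/q}.
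\end{equation}
Each nonempty level set $\{w^q>\tau\}$, $\tau>0$, is an interval $(-s,s)$ with $s\le m$. Integrating inequality \eqref{resist} of Lemma \ref{sym} over these levels gives $Q\ge Q_0$. Hence \eqref{almost} implies $\lambda^{(p)}\le\Lambda_p(\ell)$.

This holds for every $m<1/h$. Therefore $1/h\le S_0(\ell_*)$, so that $\ell_h$ exists, and \eqref{buser} follows as $m\uparrow1/h$.

It remains to treat the interval $[-\ell,\ell]$ with density proportional to $J_0$. It satisfies $CD(K,N)$ by \eqref{ode}. Taking $c=F(0)$ in the definition of $\lambda^{(p)}$ gives $\lambda^{(p)}\ge\Lambda_p(\ell)$. The set $[-\ell,0]$ shows that $h\le1/S_0(\ell)$, that is, $\ell_h\ge\ell$. Thus
\[
\Lambda_p(\ell)\le\lambda^{(p)}\le\Lambda_p(\ell_h)\le\Lambda_p(\ell).
\]
Since $\Lambda_p$ is strictly decreasing, $\ell_h=\ell$ and equality holds.
\end{proof}

The next lemma is the step that eliminates the mean curvature. It compares the two sides jointly; the corresponding comparison for a single side is false.

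\begin{lemma}\label{sym}
Let $H\in\mathbb R$ and $m>0$, and assume that the integral of $J_H$ over each half-line exceeds $m$. Then $m<S_0(\ell_*)$, and for all $0<s\le m$ and $q>1$,
\begin{equation}\label{resist}
\int_{\{|S_H|<s\}}J_H^{1-q}\,dt\ \ge\ \int_{\{|S_0|<s\}}J_0^{1-q}\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Write $J=J_H$. Let $a(s),b(s)>0$ be defined by $\int_{-a}^0J=\int_0^bJ=s$. The interval $[-a,b]$ lies in $U_H$. Denote its midpoint by $z=(b-a)/2$ and its half-length by $r=(a+b)/2$. Since the equation in \eqref{ode} is autonomous,
\[
J(z+t)=J(z)\,J_{\tilde H}(t)\quad(|t|\le r),\qquad\text{where }\tilde H=J'(z)/J(z).
\]
If $N<\infty$, both functions $\mathrm{cs}\pm\frac{\tilde H}{N-1}\mathrm{sn}$ are positive on $[0,r]$, hence so is $\mathrm{cs}$. Thus $r<\ell_*$ in all cases, and \eqref{explicit} gives
\begin{equation}\label{product}
J_{\tilde H}(t)\,J_{\tilde H}(-t)\le J_0(t)^2\qquad(|t|\le r).
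\end{equation}

We claim that $J(z)\le1$, that is, the density at the midpoint of $[-a,b]$ is at most the density at its median. By reflection we may assume $\tilde H\ge0$. The point $x=-z$ is the median of $J_{\tilde H}$ on $[-r,r]$, and $J_{\tilde H}(x)=1/J(z)$. By \eqref{explicit}, $J_{\tilde H}(t)\ge J_{\tilde H}(-t)$ for $0\le t\le r$, so $x\ge0$. It therefore suffices to show that $J_{\tilde H}$ is nondecreasing on $[0,x]$.

For $K\le0$ this is clear from \eqref{explicit}. For $K>0$, the function $J_{\tilde H}$ is symmetric about its mode $t_0\ge0$ and nondecreasing to the left of it. If $t_0\ge r$, then $x\le t_0$. If $t_0<r$, the reflection about $t_0$ maps $[t_0,r]$ into $[-r,t_0]$. So at most half of the mass of $[-r,r]$ lies to the right of $t_0$, and again $x\le t_0$. This proves the claim.

Combining the claim with \eqref{product}, we obtain
\begin{equation}\label{key}
J(z+t)\,J(z-t)\le J_0(t)^2\qquad(|t|\le r).
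\end{equation}
We use this twice, each time with the arithmetic-geometric mean inequality. First, taking $t=r$,
\[
\frac{dr}{ds}=\frac12\Big(\frac1{J(-a)}+\frac1{J(b)}\Big)\ge\frac1{J_0(r)} .
\]
Since $r(0+)=0$, it follows that $S_0(r(s))\ge s$. In particular $m<S_0(\ell_*)$, and $\{|S_0|<s\}\subset[-r,r]$. Second,
\[
\int_{-a}^bJ^{1-q}\,dt=\int_0^r\big(J(z+t)^{1-q}+J(z-t)^{1-q}\big)\,dt\ge\int_{-r}^rJ_0^{1-q}\,dt .
\]
These two facts give \eqref{resist}.
\end{proof}

\subsection{Higher eigenvalues and multi-way isoperimetric constants}

In nonnegative curvature, Proposition \ref{geo} takes a convenient form. The argument is the one behind the concavity of the isoperimetric profile; see \cite{Ba,Mi1,Mi2}.

\begin{lemma}\label{factor}
Assume $CD(0,\infty)$ and let $v\in(0,1)$. There exist an affine function $Y(u)=I(v)+H(u-v)$, positive on $[0,1]$, and a $1$-Lipschitz function $\varphi$ on $M$, such that the law of $\varphi$ has density $Y(u)$ at its quantile of order $u$, for each $u\in(0,1)$. This law has density proportional to $e^{Ht}$ on an interval of length $\int_0^1du/Y$. Moreover $h=2I(1/2)$.
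\end{lemma}

\begin{proof}
Take $d$, $\rho$ and $H$ from Proposition \ref{geo}, where now $J_H(t)=e^{Ht}$. In the sense of distributions, $\rho'\le H\rho$ on $(0,\infty)$ and $\rho'\ge H\rho$ on $(-\infty,0)$. Integrating from $0$ gives $\rho\le Y\circ G$ almost everywhere. Since $G(d)$ is uniformly distributed and $Y$ is affine, this forces $Y>0$ on $(0,1)$.

Set $\varphi=\Phi\circ d$, where $\Phi(t)=\int_v^{G(t)}du/Y(u)$. We have $0\le\Phi'\le1$, so $\varphi$ is $1$-Lipschitz, and its law is the stated one. As $\varphi$ is bounded, $1/Y$ is integrable, so $Y$ is also positive at $0$ and $1$.

The sublevel sets of $\varphi$ show that $I\le Y$. For $v\le1/2$, the inequality $Y(0)>0$ then gives $2I(1/2)\le2Y(1/2)\le Y(v)/v=I(v)/v$. Hence $h=2I(1/2)$.
\end{proof}

The $k$-th multi-way isoperimetric constant is
\[
h_k=\inf_{A_0,\dots,A_k}\ \max_{0\le i\le k}\frac{\mu^+(A_i)}{\mu(A_i)},
\]
where the infimum runs over disjoint Borel sets of positive measure.

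\begin{theorem}\label{higher}
Assume $CD(0,\infty)$. Then, for every $k\ge1$,
\[
\lambda_k\le\frac{\pi^2}4k^2h^2\qquad\text{and}\qquad h_k\le k\,h .
\]
Both are equalities for the uniform measure on an interval.
\end{theorem}

Liu \cite{Liu} proved that $\sqrt{\lambda_k}\le57\,k\,h$ and $h_k\le Ck\sqrt{\log(1+k)}\,h$, and left open the optimal order of $h_k/h$. Theorem \ref{higher} removes the logarithm and identifies both constants.

\begin{proof}
Apply Lemma \ref{factor} with $v=1/2$. Then $Y(u)=h/2+H(u-1/2)$ with $|H|<h$. Replacing $\varphi$ by $-\varphi$ if necessary, write $H=h\tanh z$ with $z\ge0$. The law of $\varphi$ lives on an interval of length $L=2z/H$, where $L=2/h$ if $H=0$. Its nonzero Neumann eigenvalues are $H^2/4+k^2\pi^2/L^2$, $k\ge1$.

Composition with $\varphi$ does not increase Rayleigh quotients. The min-max principle and the elementary inequality $\coth^2z\ge z^{-2}+2/3$ therefore give
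\[
\lambda_k\le\frac{h^2}4\,\frac{\tanh^2z}{z^2}\,(z^2+k^2\pi^2)\le\frac{h^2}4\,\frac{z^2+k^2\pi^2}{1+2z^2/3}\le\frac{\pi^2}4k^2h^2 ,
\]
with the obvious interpretation at $z=0$.

For the second bound, put $\kappa=kh$ and extend $Y$ affinely to $\mathbb R$. Define $0<u_1<\dots<u_k$ by
\[
Y(u_1)=\kappa u_1,\qquad Y(u_i)+Y(u_{i+1})=\kappa(u_{i+1}-u_i).
\]
We check that
\begin{equation}\label{last}
Y(u_k)\le\kappa(1-u_k).
\end{equation}
If $H=0$, then $u_i=(2i-1)/(2k)$ and \eqref{last} is an equality. If $H>0$, then
\[
Y(u_1)=Y(0)\frac\kappa{\kappa-H},\qquad Y(u_{i+1})=Y(u_i)\frac{\kappa+H}{\kappa-H},
\]
and \eqref{last} is equivalent to
\[
\Big(\frac{kh+H}{kh-H}\Big)^k\le\frac{Y(1)}{Y(0)}=\frac{h+H}{h-H}.
\]
This holds because $k\artanh(x/k)\le\artanh x$ for $0\le x<1$.

In particular $u_k<1$. Cut $M$ into $k+1$ sets at the quantiles of $\varphi$ of orders $u_1,\dots,u_k$. Since $\varphi$ is $1$-Lipschitz, the boundary measure of each set is at most the sum of the values $Y(u_i)$ at its one or two cuts. By construction, this sum is at most $\kappa$ times the measure of the set. Hence $h_k\le kh$.

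On $[0,1]$ we have $h=2$ and $\lambda_k=k^2\pi^2$. Among $k+1$ disjoint sets of positive measure, each has boundary measure at least $1$, and all but at most two have boundary measure at least $2$. The boundary measures thus sum to at least $2k$, which gives $h_k\ge2k$.
\end{proof}

\section{Concentration and spectral gap}\label{s4}

Set
\[
\sigma^2=\sup\{\var_\mu(F):F\text{ is $1$-Lipschitz}\}.
\]
The Poincar\'e inequality gives $\sigma^2\le\lambda_1^{-1}$ without any curvature assumption. The next theorem is the optimal converse.

\begin{theorem}\label{conc}
Assume $CD(0,\infty)$. Then every Borel set $A$ satisfies
\begin{equation}\label{logistic}
\mu^+(A)\ge\frac1\sigma\,\mu(A)\big(1-\mu(A)\big),
\end{equation}
and
\begin{equation}\label{four}
\lambda_1^{-1}\le4\sigma^2 .
\end{equation}
Neither constant can be improved.
\end{theorem}

E.~Milman \cite{Mi1,Mi2} proved both inequalities up to universal factors. On the line, $\sigma^2$ is the variance of the measure, by Hoeffding's identity, and Bobkov \cite{Bo} obtained \eqref{four} there with the constant $12$.

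Inequality \eqref{logistic} compares $I$ with the profile of the logistic distribution, whose spectral gap is known to be $1/4$; see \cite{BBC}. Using it only through Cheeger's inequality would give $16$ in \eqref{four}. To keep the whole profile, we follow the scheme of Saumard's proof of the weighted Poincar\'e inequality \cite{Sa}, with the tail integral normalized by $G(1-G)$.

\begin{proof}
Fix $v\in(0,1)$ and take $\varphi$ from Lemma \ref{factor}. Let $r$, $G$ and $s^2$ be the density, the distribution function and the variance of its law. We have $s\le\sigma$, and $r$ equals $I(v)$ at the quantile of order $v$. So \eqref{logistic} follows once we show that
\begin{equation}\label{oned}
G(1-G)\le s\,r .
\end{equation}
This inequality is invariant under affine changes of variable. For the uniform law on $[0,1]$ it holds because $1/4\le1/\sqrt{12}$. Otherwise we may assume that $r(t)=e^{-t}/(1-e^{-L})$ on $[0,L]$. Then
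\begin{equation}\label{tanh}
\frac{G(1-G)}r(t)=\frac{(1-e^{-t})(1-e^{t-L})}{1-e^{-L}}\le\tanh\frac L4 ,
\end{equation}
with equality at $t=L/2$. On the other hand, since $L/4\le\sinh(L/4)$,
\[
s^2=1-\frac{(L/2)^2}{\sinh^2(L/2)}=1-\frac{(L/4)^2}{\sinh^2(L/4)\cosh^2(L/4)}\ge\tanh^2\frac L4 .
\]
This proves \eqref{oned}, and hence \eqref{logistic}.

We turn to \eqref{four}. Let $F$ be a smooth centered function on $M$. Now let $G$ denote its distribution function and $T$ its quantile function. The function $y(u)=\int_u^1T$ is nonnegative and Lipschitz, vanishes at $0$ and $1$, and satisfies $\int_0^1y'^2=\var_\mu(F)$. For the law of $F$ we have $\mathcal L(\mathrm{Id})=y\circ G$, so \eqref{cov} gives
\[
\var_\mu(F)=\int y(G(t))\,dt .
\]
Put
\[
\psi(t)=\frac{y(G(t))}{G(t)(1-G(t))}
\]
if $0<G(t)<1$ and $t$ is not an atom of the law of $F$, and $\psi(t)=0$ otherwise. By \eqref{logistic}, the coarea formula and Sard's theorem,
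\begin{equation}\label{coarea}
\var_\mu(F)=\int\psi\,G(1-G)\,dt\le\sigma\int\psi(t)\,\mu^+(\{F>t\})\,dt=\sigma\int\psi(F)\,|\nabla F|\,d\mu .
\end{equation}

To bound $\psi(F)$, let $\beta(u)=\frac{1-2u}{2u(1-u)}$, which satisfies $\beta'+\beta^2=-\frac1{4u^2(1-u)^2}$. An integration by parts, with no boundary terms since $y$ is Lipschitz and vanishes at the endpoints, gives
\[
0\le\int_0^1(y'-\beta y)^2\,du=\int_0^1y'^2\,du-\frac14\int_0^1\frac{y^2}{u^2(1-u)^2}\,du .
\]
We have $G(T(u))=u$ whenever $T(u)$ is not an atom. Consequently
\[
\int\psi(F)^2\,d\mu\le\int_0^1\frac{y^2}{u^2(1-u)^2}\,du\le4\var_\mu(F).
\]
The Cauchy--Schwarz inequality in \eqref{coarea} now yields $\var_\mu(F)\le4\sigma^2\int|\nabla F|^2d\mu$, which is \eqref{four}.

For optimality, take the density proportional to $e^{-t}$ on $[0,L]$, for which $\sigma=s\le1$. Here $\lambda_1=1/4+\pi^2/L^2$, and by \eqref{tanh} the set $A=[0,L/2]$ satisfies $\mu(A)(1-\mu(A))=\tanh(L/4)\,\mu^+(A)$. Letting $L\to\infty$ shows that the constants in \eqref{logistic} and \eqref{four} are the best possible.
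\end{proof}

\end{document}
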